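\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\W}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1:} {\it #2.}}
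\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}

\begin{document}

\title[Infinite cascades on general backgrounds]{Infinite cascades on general backgrounds for the defocusing cubic half-wave equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B40, 35Q55, 37D25, 37K55}

\begin{abstract}
X. Chen recently found solutions of the defocusing cubic half-wave equation on the circle whose Sobolev norms grow exponentially. They consist of bubbles which collapse on a plane wave. We show that the plane wave plays no special role. For every invariant probability measure on $H^s$, $s>1/2$, almost every bounded trajectory which is not constant in space is the weak asymptotic profile of a solution with exponentially growing Sobolev norms. No smallness, symmetry, stability or nonresonance is assumed. Consequently, every solution in $H^s$ which is not constant in space either is unbounded, or approaches in $L^2$ the set of data of such cascades along a set of times of density one. The key ingredient is a sharp sum rule: the integral of the collapse rates of all possible right-moving bubbles is bounded from below by the kinetic energy of the left-moving waves.
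\end{abstract}

\keywords{Half-wave equation, growth of Sobolev norms, bubbling, Lyapunov exponents, sum rule, invariant measures}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The equation and its conservation laws}

This paper is about the long-time behavior of the solutions of
\begin{equation}
\label{hw}
i\pa_tu=|D|u+|u|^2u,\qquad (t,x)\in\R\times\T,\qquad \T:=\R/2\pi\Z,\qquad D:=-i\pa_x.
\end{equation}
The circle carries the measure $\frac{dx}{2\pi}$. We write $u_+=\Pi_+u$ for the part of $u$ with frequencies $n\geq0$, and $u_-:=u-u_+$. By \cite[Proposition 1]{GG2012}, equation \eqref{hw} generates a global flow $\mathsf S_t$ on $H^s(\T)$ for each $s>\frac12$. This flow preserves
$$M(u):=\sum_n|\hat u(n)|^2,\qquad P(u):=\sum_nn|\hat u(n)|^2,\qquad E(u):=\frac12\|u\|_{\dot H^{\frac12}}^2+\frac14\|u\|_{L^4}^4,$$
where $\|u\|_{\dot H^{\frac12}}^2:=\sum_n|n||\hat u(n)|^2$. We shall use the combination
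\begin{equation}
\label{defH}
\cH(u):=E(u)-\frac{P(u)}2-\frac{M(u)^2}4=\|u_-\|_{\dot H^{\frac12}}^2+\frac14\big\||u|^2-M(u)\big\|_{L^2}^2.
\end{equation}
If $\cH(u_0)=0$, the solution is simply $e^{-iM(u_0)t}u_0(x-t)$. If $u_0$ is not constant, then $\cH$ is positive at $u_0$ or at its image under the reflection $x\mapsto-x$, which is a symmetry of \eqref{hw}.

\subsection{Unbounded Sobolev orbits}

The conservation laws bound the $H^{\frac12}$ norm and no higher one. A solution with $\limsup_{t\to+\infty}\|u(t)\|_{H^s}=+\infty$, where $s>\frac12$, is called an {\it infinite cascade} in $H^s$. The search for such orbits on compact domains goes back to Bourgain \cite{Bo2000}, who raised the question for the cubic Schr\"odinger equation on $\T^2$. Arbitrarily large finite growth was obtained for that equation in \cite{CKSTT,GK}. Unbounded orbits were found for its resonant system in \cite{Hani}, and on $\R\times\T^d$ in \cite{HPTV}. Chen \cite{ChNLS} has now answered Bourgain's question, and has announced a version with smooth data \cite{ChNote}. His constructions rest on finite-gap solutions of the integrable one-dimensional equation.

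Once cascades are known to exist, one wants to know how widespread they are. In the constructions for non-integrable equations, the low frequencies perform a motion which is chosen in advance and known in detail. This leaves open whether cascades are tied to a few special regimes, or whether they accompany general solutions, about whose dynamics nothing is known.

\subsection{From the Szeg\H{o} equation to the half-wave equation}

Small solutions of \eqref{hw} with nonnegative frequencies follow the cubic Szeg\H{o} equation $i\pa_tw=\Pi_+(|w|^2w)$ for a long finite time \cite{GG2012,Po}. That equation is integrable \cite{GG2010}, and G\'erard and Grellier showed that its unbounded orbits are generic in the sense of Baire \cite[Theorem 1]{GG2017}. They asked whether \eqref{hw} has any unbounded orbit \cite[Remark 1]{GG2017}. Xu \cite{Xu2014,Xu2015} found exponentially growing rational solutions of the Szeg\H{o} equation perturbed by a multiple of $\hat w(0)$.

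Chen \cite{Ch} answered the question of G\'erard and Grellier. He observed that Xu's model appears inside \eqref{hw} on the sublattices $-K+N\Z$, $1\leq K\leq N$, and he corrected Xu's trajectories into exact solutions, which grow exponentially in $H^s$ for $\frac12<s<\frac32$. These solutions consist of finitely many bubbles which collapse on the plane wave $\sqrt Me^{-iKx-i(K+M)t}$. The plane wave is used twice: the rate of collapse is computed explicitly, and so is the linearized flow, which has no exponential instability on the sublattice. To our knowledge, these are the only cascades for \eqref{hw} in the literature. The equation on the line is treated in \cite{ChLine}.

\subsection{Statement of the results}

In the whole paper we fix
$$\tfrac12<r<s<\tfrac32.$$
A {\it bounded solution} is a solution $b\in\mathcal C(\R,H^s)$ of \eqref{hw} with $\sup_{t\geq0}\|b(t)\|_{H^s}<\infty$. This includes the solutions which are bounded in a higher Sobolev space. We denote by $\omega(b)$ the set of limit points of $b(t)$ in $H^r$ as $t\to+\infty$. We let $\mathcal C_r$ be the set of data of {\it exponential cascades}, that is, of the functions $u_0\in H^r$ for which there is $\Lambda>0$ such that
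\begin{equation}
\label{defC}
\|\mathsf S_tu_0\|_{H^\sigma}=e^{(\sigma-\frac12)\Lambda t+o(t)}\quad\mbox{as }t\to+\infty,\qquad\mbox{for all }\tfrac12<\sigma\leq r.
\end{equation}
Our first result applies to every solution which depends on $x$.

\begin{theorem}[Every orbit is a cascade or approaches cascades]
\label{thmall}
Let $b\in\mathcal C(\R,H^s)$ be a solution of \eqref{hw} such that $b(0)$ is not a constant function. Then either $b$ is an infinite cascade in $H^s$, or the following holds.
\begin{enumerate}
\item {\rm (}A cascade on the limit set{\rm ).} There are a solution $b_\infty$ with values in $\omega(b)$ and a solution $u$ with $u(0)\in\mathcal C_r$ such that $u(t)-b_\infty(t)$ tends to zero as $t\to+\infty$, weakly in $H^{\frac12}$ and exponentially fast in $H^\sigma$ for each $\sigma<\frac12$.
\item {\rm (}Approach in the mean{\rm ).} For each $\sigma<\frac12$,
$$\lim_{T\to+\infty}\frac1T\int_0^T\operatorname{dist}_{H^\sigma}\big(b(t),\mathcal C_r\big)\,dt=0.$$
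\end{enumerate}
\end{theorem}

\noindent{\it The rate of collapse}. Let $b$ be a bounded solution. A right-moving bubble on $b$ has two parameters: the characteristic $x=x_0+t$ along which it travels, and its kinetic energy $Q>0$. Its width is $|p(t)|^2$, where $p$ solves the real-linear equation
\begin{equation}
\label{eqp}
i\dot p=\Big(|c(t)|^2+\frac Q2\Big)p+\sqrt Q\,c(t)\,\bar p,\qquad c(t):=b(t,x_0+t).
\end{equation}
Let $\Phi(t;x_0,Q)\in SL_2(\R)$ be the fundamental matrix of \eqref{eqp} on $\C\simeq\R^2$, and let
\begin{equation}
\label{defLambda}
\Lambda_b(x_0,Q):=\limsup_{t\to+\infty}\frac2t\log\|\Phi(t;x_0,Q)\|\geq0.
\end{equation}

\begin{theorem}[Sum rule]
\label{thmsum}
Every bounded solution $b$ satisfies
\begin{equation}
\label{sumrule}
\int_\T\int_0^{+\infty}\Lambda_b(x_0,Q)\,dQ\,\frac{dx_0}{2\pi}\geq4\pi\limsup_{T\to+\infty}\frac1T\int_0^T\|b_-(t)\|_{\dot H^{\frac12}}^2\,dt.
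\end{equation}
The right hand side is positive if and only if $\cH(b)>0$.
\end{theorem}

\noindent{\it The solutions}. The next theorem turns these positive rates into solutions of \eqref{hw}.

\begin{theorem}[Bubbling on almost every background]
\label{thmmain}
Let $\mu$ be a Borel probability measure on $H^s$ which is invariant under the flow. For $\mu$-almost every $b_0$ such that $b(t):=\mathsf S_tb_0$ is a bounded solution and $\cH(b_0)>0$, there is a set of pairs $(x_0,Q)\in\T\times(0,+\infty)$ of positive Lebesgue measure, for each of which $\Lambda:=\Lambda_b(x_0,Q)$ is positive and \eqref{hw} has a solution $u\in\mathcal C(\R,H^r)$ with the following properties.
\begin{enumerate}
\item {\rm (}Description{\rm ).} There are a number $\nu>0$ and complex functions $\beta(t)$, $\zeta(t)$, with $|\beta|^2=Q$, $\zeta(t)\to0$ and $\Im\zeta(t)=e^{-\Lambda t+o(t)}$, such that, as $t\to+\infty$,
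\begin{equation}
\label{description}
u(t,x)=b(t,x)-\frac{2i\beta(t)\,\Im\zeta(t)}{\tan\big(\frac{x-x_0-t}2\big)-\overline{\zeta(t)}}+O_{H^r}(e^{-\nu t}).
\end{equation}
\item {\rm (}Growth{\rm ).} The solution $u$ satisfies \eqref{defC}. The difference $u(t)-b(t)$ tends to zero weakly in $H^{\frac12}$, and exponentially fast in $H^\sigma$ for each $\sigma<\frac12$.
\item {\rm (}Conservation laws{\rm ).} $M(u)=M(b)$, $P(u)=P(b)+Q$ and $E(u)=E(b)+\frac Q2$.
\end{enumerate}
\end{theorem}

The condition $\cH(b_0)>0$ is necessary. Indeed, item (3) gives $\cH(u)=\cH(b)$, and the solutions with $\cH=0$ have constant Sobolev norms. Together with its mirror image, which produces left-moving bubbles, the theorem covers all backgrounds except the functions which are constant in $x$.

\begin{corollary}[Limit sets and levels of cascades]
\label{cor}
\leavevmode
\begin{enumerate}
\item Let $\mathcal K$ be an invariant set which is bounded in $H^s$, compact in $H^r$, and contains a nonconstant function. Assume that $\mathcal K$ is minimal or, more generally, that it is the support in $H^r$ of an ergodic invariant measure. Then $\mathcal K$ is the set of weak $H^{\frac12}$ limit points, as $t\to+\infty$, of an exponential cascade.
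\item For all $M_0>0$ and $h_0>0$ there is an infinite cascade $u$ in $H^r$ with $M(u)=M_0$ and $\cH(u)=h_0$.
\end{enumerate}
\end{corollary}

\subsection{Comments on the results}\leavevmode

\smallskip\noindent
1. {\it The backgrounds}. Corollary \ref{cor} applies to the closure of every nonconstant traveling wave and of every nonconstant periodic, quasi-periodic or almost periodic orbit in $H^s$. It applies equally to the support of a chaotic ergodic measure. The background may be large, it may be linearly unstable, and its regularity may be arbitrarily close to that of the energy space.

\smallskip\noindent
2. {\it Plane waves}. For $b=\sqrt Me^{-iKx-i(K+M)t}$, $K\geq1$, equation \eqref{eqp} has constant coefficients in a rotating frame, and $\Lambda_b^2=\big(8KM-(Q-M-2K)^2\big)_+$. This is the rate found in \cite{Ch}. Its integral in $Q$ is $4\pi KM$, so that \eqref{sumrule} is an equality and the constant $4\pi$ is optimal. In this case \cite{Ch} gives finer information than Theorem \ref{thmmain}, including several bubbles, exact constants and uniqueness.

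\smallskip\noindent
3. {\it The role of the defocusing sign}. Up to a change of gauge, \eqref{eqp} is the spectral problem of Kaup and Newell \cite{KN}, with time in the role of the space variable. The proof of \eqref{sumrule} follows the tradition of trace formulas, in which the zeros of an entire function contribute with a definite sign; see for instance \cite{DK}. What is specific to \eqref{hw} is the value of the relevant trace. It is the time average of $\Re\big(\bar c\,(i\dot c-|c|^2c)\big)$, and by the equation, the mean of this quantity over all characteristics is $2\|b_-\|_{\dot H^{1/2}}^2$. For the focusing equation the corresponding mean has the opposite sign, and the argument gives nothing.

\smallskip\noindent
4. {\it What is not proved}. We do not prove that cascades are generic, or even dense, in $H^s$. The analogue for \eqref{hw} of \cite[Theorem 1]{GG2017} remains open. Our cascades are close to their background only in topologies weaker than that of the energy norm, because the sum rule does not provide small values of $Q$. They have finite regularity, like those of \cite{Ch}.

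\subsection{Strategy of the proof}\leavevmode

\step{1}{The profile} We add to $b$ a multiple of $\theta-1$, where $\theta$ is a Blaschke factor whose zero is close to the circle. When $b$ is frozen at its value $c(t)$ on the characteristic, the parameters of the bubble obey a closed system, which reduces to \eqref{eqp} for any function $c$. This extends the trajectories of \cite{Xu2014,Ch}.

\step{2}{The sum rule} We let $Q$ be complex. For large imaginary $Q$, the Riccati equation associated with \eqref{eqp} has an explicit approximate solution, built from the resolvent of $|D|-D$. The Poisson inequality carries the resulting lower bound to the real axis, where only the positive half-line contributes.

\step{3}{The linearized flow around the background} This flow is nearly isometric at high frequencies. The multiplicative ergodic theorem therefore applies, and it allows us to solve the linearized equation with an exponentially decaying forcing, as in Pesin's construction of stable manifolds \cite{Pe,Ru82}.

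\step{4}{The linearized flow around the profile} We take three ideas from \cite{Ch}: a time-dependent norm in which the bubble has size one, the multiplication of the positive frequencies by $\theta^2$, and the fast rotation of the negative frequencies. With them we reduce the linearized operator to the one of Step 3 and to a triangular system of four real equations, up to terms whose time averages are exponentially small. A contraction argument concludes.

\medskip

Steps 1 and 2 occupy Section \ref{secprofile}. Section \ref{secback} contains Step 3, and Section \ref{seclin} the linear part of Step 4. The main results are proved in Section \ref{secproof}.

\medskip

\noindent{\bf Notations}. We put $\delta:=s-\frac12$ and $\rho:=r-\frac12$, so that $0<\rho<\delta<1$. We write $\la n\ra:=(1+n^2)^{\frac12}$, $\|f\|_{H^\sigma}^2:=\sum_n\la n\ra^{2\sigma}|\hat f(n)|^2$ and $\|f\|_\W:=\sum_n|\hat f(n)|$. For a function $g$ on $\T$, $g(0)$ is its value at the point $0\in\T$. A dot is a time derivative. The constants in $\lesssim$ and $\sim$ never depend on time. Operators are only assumed to be real-linear.

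\section{Profiles on a given background}
\label{secprofile}

In this section $b$ is a bounded solution.

\subsection{The moving frame}

Fix $x_0\in\T$. For $v(t,y):=u(t,x_0+t+y)$, equation \eqref{hw} becomes
\begin{equation}
\label{eqv}
\mathcal E(v):=i\pa_tv-Lv-|v|^2v=0,\qquad L:=|D|-D.
\end{equation}
The symbol of $L$ is $L_n=0$ for $n\geq0$, and $L_n=2|n|$ for $n<0$. Let $B(t,y):=b(t,x_0+t+y)$, so that $c(t)=B(t,0)$. We have $e^{-itL}f=f_++f_-(\cdot+2t)$, and $H^s$ embeds in the H\"older space $\mathcal C^\delta$. The Duhamel formula therefore gives
\begin{equation}
\label{holder}
|c(t)|\lesssim1,\qquad|c(t)-c(t')|\lesssim|t-t'|^\delta,\qquad t,t'\geq0.
\end{equation}

\subsection{One bubble}

For $\zeta\in\C$ with $\lambda:=\Im\zeta>0$, let
$$\theta(y):=\frac{\tan(y/2)-\zeta}{\tan(y/2)-\bar\zeta},\qquad\varphi(y):=\theta(y)-1=\frac{-2i\lambda}{\tan(y/2)-\bar\zeta}.$$
Since $|\theta|=1$, we have $\bar\varphi=-\bar\theta\varphi$ and $|\varphi|^2=-\varphi-\bar\varphi$. Moreover,
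\begin{equation}
\label{phiformula}
\varphi=\frac{2i\lambda}{\bar\zeta-i}\,\frac{1+e^{iy}}{1-\varrho e^{iy}},\qquad\varrho:=\frac{i+\bar\zeta}{i-\bar\zeta},\qquad1-|\varrho|^2=\frac{4\lambda}{|\zeta+i|^2}.
\end{equation}
Thus $\theta$ is a Blaschke factor in the variable $e^{iy}$, and it has only nonnegative frequencies. By logarithmic differentiation, for $a\in\C$,
\begin{equation}
\label{dtheta}
\frac d{d\tau}\Big|_{\tau=0}\theta_{\zeta+\tau\lambda a}=\frac i2\,\theta\,(a\bar\varphi+\bar a\varphi)=\frac i2(\bar a\theta-a)\varphi.
\end{equation}
Given $\beta\in\C$, we define the profile $U$, the frozen profile $A$, and two auxiliary quantities by
$$U:=B+\beta\varphi,\qquad A:=c+\beta\varphi,\qquad\alpha:=c-\beta,\qquad q:=\bar\alpha\beta\varphi+\alpha\bar\beta\bar\varphi.$$
We let the parameters evolve according to
\begin{equation}
\label{ode}
i\dot\beta=\big(|c|^2+|\alpha|^2\big)\beta,\qquad\dot\zeta=-2\lambda\alpha\bar\beta.
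\end{equation}

\begin{proposition}[Algebra of the bubble]
\label{propalgebra}
Every solution of \eqref{ode} with $\lambda>0$ satisfies
\begin{equation}
\label{algebra}
|A|^2=|c|^2+q,\qquad i\pa_t\theta=q\theta,\qquad i\pa_t(\beta\varphi)-\big(|A|^2A-|c|^2c\big)=-\alpha^2\bar\beta\bar\varphi.
\end{equation}
\end{proposition}

\begin{proof}
The first identity follows from $|\varphi|^2=-\varphi-\bar\varphi$, and the second one from \eqref{dtheta} with $a=-2\alpha\bar\beta$. Since $A=\alpha+\beta\theta$, they give
$$|A|^2A-|c|^2c=|c|^2\beta\varphi+q\alpha+q\beta\theta,\qquad i\pa_t(\beta\varphi)=\big(|c|^2+|\alpha|^2\big)\beta\varphi+q\beta\theta.$$
The difference of these two expressions is $|\alpha|^2\beta\varphi-q\alpha=-\alpha^2\bar\beta\bar\varphi$.
\end{proof}

\begin{lemma}[A collapsing bubble]
\label{lemmacollapse}
Assume that the upper limit in \eqref{defLambda} is a limit, and that $\Lambda:=\Lambda_b(x_0,Q)>0$. Then \eqref{ode} has a solution on $[0,+\infty)$ with the following properties.
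\begin{enumerate}
\item {\rm (}Parameters{\rm ).} $|\beta|^2=Q$, $|\dot\beta|\lesssim1$, $|\dot\lambda|\lesssim\lambda$, $\lambda(t)=e^{-\Lambda t+o(t)}$ and $|\zeta(t)|\leq e^{-\Lambda t+o(t)}$.
\item {\rm (}Fourier coefficients{\rm ).} There is $T_0\geq0$ such that, for $t\geq T_0$, $k\geq0$, $1\leq j\leq3$ and $\sigma\geq0$,
\begin{equation}
\label{fourier}
|\widehat{\varphi^j}(k)|\lesssim\lambda e^{-\lambda k/2},\qquad\|\varphi\|_{H^\sigma}\sim\lambda^{\frac12-\sigma},\qquad\|\varphi\|_{\dot H^{\frac12}}=1.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following deterministic form of the Oseledets theorem \cite[Section 1]{Ru79}. If $(M_n)$ is a bounded sequence in $SL_2(\R)$ and $\frac1n\log\|M_n\cdots M_1\|\to\ell>0$, then there is a vector $p_0\neq0$ with $\frac1n\log|M_n\cdots M_1p_0|\to-\ell$. Since \eqref{eqp} has bounded coefficients, we obtain a solution $p$ such that $\lambda:=|p|^2=e^{-\Lambda t+o(t)}$.

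Let $\beta:=-\sqrt Q\,p/\bar p$. Then \eqref{eqp} reads $i\dot p/p=|c|^2+\frac Q2-c\bar\beta$. Taking twice the real part and twice the imaginary part, we get
$$i\dot\beta/\beta=2|c|^2+Q-2\Re(c\bar\beta)=|c|^2+|\alpha|^2,\qquad\dot\lambda/\lambda=-2\Im(c\bar\beta)=-2\Im(\alpha\bar\beta).$$
Hence $\zeta(t):=2\int_t^{+\infty}\lambda\alpha\bar\beta\,d\tau$ has the imaginary part $\lambda$, the pair $(\beta,\zeta)$ solves \eqref{ode}, and item (1) holds.

By \eqref{phiformula}, $|\hat\varphi(0)|\leq2\lambda$ and $|\hat\varphi(k)|=(1-|\varrho|^2)|\varrho|^{k-1}$ for $k\geq1$, with $1-|\varrho|^2=4\lambda(1+o(1))$. This gives the norms in \eqref{fourier}. It also gives $|\hat\varphi(k)|\lesssim\lambda e^{-\lambda k}$ for large $t$, hence $|\widehat{\varphi^j}(k)|\lesssim\lambda^j(k+1)^{j-1}e^{-\lambda k}\lesssim\lambda e^{-\lambda k/2}$.
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem \ref{thmsum}}{Proof of Theorem 1.2}}

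In this subsection $B(t,y):=b(t,t+y)$, and $y$ labels the characteristic, so that $c(t)=B(t,y)$. The constants $C$ only depend on $s$ and on the bound of $b$ in $H^s$.

\begin{proof}[Proof of Theorem \ref{thmsum}]
\step{1}{An entire function} For $\varsigma\in\C$ and $z:=\varsigma^2$, consider
\begin{equation}
\label{complexsystem}
i\frac d{dt}\begin{pmatrix}p_1\\p_2\end{pmatrix}=\begin{pmatrix}|c|^2+\frac z2&\varsigma c\\-\varsigma\bar c&-|c|^2-\frac z2\end{pmatrix}\begin{pmatrix}p_1\\p_2\end{pmatrix},\qquad\begin{pmatrix}p_1(0)\\p_2(0)\end{pmatrix}=\begin{pmatrix}0\\1\end{pmatrix}.
\end{equation}
For fixed $T>0$ and $y$, the number $p_2(T)$ is an even entire function of $\varsigma$, hence an entire function $F(z)$. The energy estimate gives
$$\log|F(z)|\leq\tfrac T2|\Im z|+CT|z|^{\frac12}.$$
If $z\leq0$, the matrix in \eqref{complexsystem} is Hermitian, so that $|F(z)|\leq1$. If $z=Q>0$, the system is the complexification of \eqref{eqp}, written for the pair $(p,\bar p)$, so that $|F(Q)|\leq\|\Phi(T;y,Q)\|\leq e^{CT\sqrt Q}$.

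In the lower half-plane, the function $F(z)\exp\big(-\frac{iTz}2-2CT\sqrt{iz}\big)$ is bounded, and $\Re\sqrt{iz}$ is the Poisson integral of its boundary values. The Poisson inequality for bounded holomorphic functions thus gives, for $Y>0$,
\begin{equation}
\label{poisson}
\log|F(-iY)|\leq\frac{TY}2+\frac1\pi\int_0^{+\infty}\frac Y{Q^2+Y^2}\log\|\Phi(T;y,Q)\|\,dQ.
\end{equation}

\step{2}{The Riccati equation} Let $z=-iY$, with $Y$ large. As long as $p_2\neq0$, the function $\psi:=\varsigma p_1/p_2$ satisfies
\begin{equation}
\label{riccati}
i\dot\psi=z(\psi+B)+\bar B(\psi+B)^2-|B|^2B,\qquad\frac d{dt}\log|p_2|=\frac Y2-\Im\big(\bar B(\psi+B)\big).
\end{equation}
We now use the equation satisfied by $B$. Let $J:=L(L-z)^{-1}$, acting in the variable $y$. Since $(1-J)L=-zJ$ is bounded, \eqref{eqv} gives, in $\mathcal C(\R,H^s)$,
$$i\pa_t(1-J)B=-zJB+|B|^2B-J(|B|^2B).$$
Let $e:=\psi+(1-J)B$, so that $\psi+B=e+JB$. Adding the last equation to \eqref{riccati}, we find
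$$i\dot e=-iYe+\bar B(e+JB)^2-J(|B|^2B).$$
The symbol of $J$ is bounded by $\min(1,2|n|/Y)$. Hence $\|Jf\|_{L^\infty}\leq\epsilon_Y\|f\|_{H^s}$, where $\epsilon_Y$ denotes a quantity which tends to zero as $Y\to+\infty$. We also have $|e(0)|\leq C$. For $Y$ large, we get $\frac d{dt}|e|\leq-\frac Y2|e|+C\epsilon_Y$ as long as $|e|\leq|e(0)|+1$. By continuity, $\psi$ stays bounded, $p_2$ never vanishes, and
\begin{equation}
\label{bounde}
|e(t)|\leq C\exp(-Yt/2)+C\epsilon_Y/Y,\qquad t\geq0,\ \ y\in\T.
\end{equation}

\step{3}{The average over the characteristics} By the Parseval identity, and since $s>\frac12$,
$$-\Im\int_\T\bar B\,JB\,\frac{dy}{2\pi}=\sum_n\frac{YL_n}{L_n^2+Y^2}|\hat B(t,n)|^2\geq\frac1Y\Big(2\|b_-(t)\|_{\dot H^{\frac12}}^2-C\epsilon_Y\Big).$$
We integrate the second identity of \eqref{riccati} over $[0,T]\times\T$, and we use \eqref{bounde} and \eqref{poisson}. The terms $\frac{TY}2$ cancel, and multiplication by $\frac YT$ gives
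$$\frac1\pi\int_\T\int_0^{+\infty}\frac{Y^2}{Q^2+Y^2}\,\frac{\log\|\Phi(T;y,Q)\|}T\,dQ\,\frac{dy}{2\pi}\geq\frac2T\int_0^T\|b_-(t)\|_{\dot H^{\frac12}}^2\,dt-C\epsilon_Y-\frac CT.$$
For fixed $Y$, the integrand on the left is dominated by the integrable function $CY^2\sqrt Q/(Q^2+Y^2)$. We take the upper limit as $T\to+\infty$ with the reverse Fatou lemma, we bound $\frac{Y^2}{Q^2+Y^2}$ by $1$, and we let $Y\to+\infty$. This proves \eqref{sumrule}.

\step{4}{Positivity} If $\cH(b)=0$, then $b_-=0$. Conversely, assume that the right hand side of \eqref{sumrule} vanishes. Then there are times $t_k\geq0$ with $\int_{t_k}^{t_k+k}\|b_-\|_{\dot H^{1/2}}^2\,dt\to0$. Along a subsequence, $B(t_k)$ converges in $H^r$ to a function $B_0$. By continuity of the flow, the solution of \eqref{eqv} with datum $B_0$ is bounded in $H^s$ and has no negative frequencies for $t\geq0$. It is therefore equal to $B_0e^{-it|B_0|^2}$, and these functions of $y$ are equicontinuous.

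If $B_0(y)\neq0$ and $|B_0(y')|\neq|B_0(y)|$, there is a time at which the values of this solution at $y$ and $y'$ differ by at least $|B_0(y)|$. Hence $|B_0|$ is locally constant on $\{B_0\neq0\}$, and by continuity it is constant. By \eqref{defH}, $\cH(b)=\cH(B_0)=0$.
\end{proof}

\section{The linearized flow around the background}
\label{secback}

We consider the equation
\begin{equation}
\label{linb}
i\pa_tw-|D|w-2|b|^2w-b^2\bar w=f,
\end{equation}
and we denote by $W(t,\tau)$ the propagator of the homogeneous equation from time $\tau$ to time $t$. In this section, $r_0$ is a number of the form $\frac12+\frac1j\leq r$, where $j$ is a positive integer.

We say that a bounded solution $b$ is {\it regular} if, for every such $r_0$ and all $0<\kappa'<\kappa$, there is a real-linear map which associates with $f$ a solution $w\in\mathcal C([0,+\infty),H^{r_0})$ of \eqref{linb} such that
\begin{equation}
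\label{regular}
\big\|e^{\kappa't}w\big\|_{L^\infty([0,+\infty),H^{r_0})}\lesssim\big\|e^{\kappa t}f\big\|_{L^\infty([0,+\infty),H^{r_0})}
\end{equation}
whenever the right hand side is finite. We shall prove that almost every bounded solution is regular.

\subsection{High frequencies}

For $N\geq1$, let
$$\m(n):=\la n\ra^{r_0}\min(\la n\ra,N)^{r-r_0},\qquad\|w\|_\m^2:=\sum_n\m(n)^2|\hat w(n)|^2.$$
This is the $H^{r_0}$ norm for $N=1$, and it increases to the $H^r$ norm as $N\to+\infty$.

\begin{lemma}[High frequencies]
\label{lemmahigh}
Let $\sup_{t\geq0}\|b(t)\|_{H^s}\leq R$.
\begin{enumerate}
\item {\rm (}Near isometry{\rm ).} For each $\gamma>0$ there is a constant $C_\gamma$, which depends on $R$ but not on $N$ or on $b$, such that
$$\|W(t,\tau)w\|_\m\leq(1+\gamma)\|w\|_\m+C_\gamma\|w\|_{L^2},\qquad t,\tau\geq0,\ \ |t-\tau|\leq1.$$
\item {\rm (}Gain of regularity{\rm ).} Let $\kappa>0$, and let $w$ solve \eqref{linb} with $\|w(t)\|_{H^{r_0}}+\|f(t)\|_{H^r}\leq e^{-\kappa t}$ for $t\geq0$. Then $\|w(t)\|_{H^r}\lesssim e^{-\kappa t}$ for $t\geq0$.
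\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{Reduction to smooth coefficients} Uniformly in $N$, we have $\m(n+k)\lesssim\m(n)+\m(k)$ and $\la n\ra^{r_0}\leq\m(n)\leq\la n\ra^r$. Young's inequality gives $\|Vw\|_\m\lesssim\|V\|_{H^r}\|w\|_\m$. Consider on $[0,1]$ the equation
$$i\pa_tw=|D|w+V_1w+V_2\bar w,\qquad V_1\ \mbox{real}.$$
By the Gronwall lemma, its propagator is bounded for the norm $\|\cdot\|_\m$, and it is a Lipschitz function of $(V_1,V_2)$ on the bounded subsets of $\mathcal C([0,1],H^r)^2$, uniformly in $N$. By the Ascoli theorem, the pairs $(2|b|^2,b^2)(t_0+\cdot)$, for all $t_0\geq0$ and all $b$ as in the statement, form a precompact subset of this space. It is therefore enough to prove item (1) for one fixed pair of trigonometric polynomials in $x$ whose coefficients are smooth in $t$.

\step{2}{The energy identity} For such a pair, writing $w_n:=\hat w(t,n)$,
$$\frac d{dt}\|w\|_\m^2=\frac1i\sum_{n,k}\big(\m(n)^2-\m(k)^2\big)\hat V_1(n-k)w_k\overline{w_n}+2\Im\sum_{n,k}\m(n)^2\hat V_2(n+k)\overline{w_k}\,\overline{w_n}.$$
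In the first sum, $n-k$ is bounded and $|\m(n)-\m(k)|\lesssim\m(n)/\la n\ra$. In the second one, $n+k$ is bounded. We write $w=e^{-it|D|}\tilde w$, so that $\|\pa_t\tilde w\|_\m\lesssim\|w\|_\m$, and we integrate the factor $e^{it(|n|+|k|)}$ by parts in time when $(n,k)\neq(0,0)$. Both sums gain a factor $\la n\ra^{-1}$, and we obtain
$$\|w(t)\|_\m^2\leq\|w(\tau)\|_\m^2+C\sup_{[0,1]}\|w\|_\m\,\sup_{[0,1]}\|\la D\ra^{-1}w\|_\m.$$
For each $n_0\geq1$, $\|\la D\ra^{-1}w\|_\m\leq n_0^{-1}\|w\|_\m+\la n_0\ra^r\|w\|_{L^2}$. We take $n_0$ large and use the Gronwall bounds in $\|\cdot\|_\m$ and in $L^2$. This proves item (1).

\step{3}{Gain of regularity} Choose $\gamma$ with $1+\gamma<e^\kappa$. By item (1) and the Duhamel formula,
$$\|w(t)\|_\m\leq(1+\gamma)\|w(t+1)\|_\m+Ce^{-\kappa t},$$
where $C$ does not depend on $N$. For fixed $N$ the norm $\|\cdot\|_\m$ is equivalent to that of $H^{r_0}$, so that $(1+\gamma)^n\|w(t+n)\|_\m\to0$ as $n\to+\infty$. Iteration gives $\|w(t)\|_\m\lesssim e^{-\kappa t}$ uniformly in $N$, and we let $N\to+\infty$.
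\end{proof}

\subsection{Almost every background is regular}

We use the multiplicative ergodic theorem in infinite dimension, which originates in the work of Ruelle \cite{Ru82}. The following statement is a special case of the theorem of Lian and Lu \cite[Theorem 4.1]{LL}.

\begin{theorem}[Multiplicative ergodic theorem]
\label{thmmet}
Let $\mathsf T$ be an invertible measure-preserving transformation of a probability space, and let $X$ be a separable real Hilbert space. Let $\mathsf A(\xi)$ be a strongly measurable family of invertible operators on $X$, with $\|\mathsf A(\xi)^{\pm1}\|$ uniformly bounded, such that the distance from each $\mathsf A(\xi)$ to the compact operators is at most $1$. Denote by $\mathsf A^n(\xi)$, $n\in\Z$, the cocycle generated by $\mathsf A$ over $\mathsf T$. For every $\kappa>0$ outside a countable set, there is a strongly measurable family of projections $\mathsf P(\xi)$ of finite rank such that, almost everywhere, $\mathsf A(\xi)\mathsf P(\xi)=\mathsf P(\mathsf T\xi)\mathsf A(\xi)$ and
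$$\limsup_{n\to+\infty}\frac1n\log\|\mathsf A^n(\xi)(1-\mathsf P(\xi))\|<\kappa,\qquad\limsup_{n\to+\infty}\frac1n\log\|\mathsf A^{-n}(\xi)\mathsf P(\xi)\|<-\kappa.$$
\end{theorem}

Here the assumption on the distance to the compact operators makes the index of compactness of the cocycle nonpositive. The range of $\mathsf P$ is the sum of the Oseledets spaces with exponents larger than $\kappa$. The exceptional values of $\kappa$ are those which are Lyapunov exponents on a set of positive measure.

\begin{proposition}[Typical backgrounds]
\label{proptypical}
Let $\mu$ be an invariant Borel probability measure on $H^s$. For $\mu$-almost every $b_0$ which generates a bounded solution $b$, this solution is regular, and the upper limit in \eqref{defLambda} is a limit for almost every $(x_0,Q)$.
\end{proposition}

\begin{proof}
\step{1}{The base} The function $G(b_0):=\sup_{t\geq0}\|\mathsf S_tb_0\|_{H^s}$ satisfies $G\circ\mathsf S_{-1}\geq G$, and these two functions have the same law. They are thus equal almost everywhere. Hence, up to a null set, the data of bounded solutions form the union of the invariant sets
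$$\Omega_R:=\Big\{b_0\in H^s:\ \sup_{t\in\R}\|\mathsf S_tb_0\|_{H^s}\leq R\Big\},\qquad R=1,2,\dots,$$
and we may assume that $\mu(\Omega_R)=1$.

\step{2}{Existence of the rates} For fixed $Q$, the matrices $\Phi$ form a cocycle with bounded generator over the flow $(b_0,x_0)\mapsto(\mathsf S_tb_0,x_0+t)$, which preserves $\mu\otimes\frac{dx_0}{2\pi}$. By the Furstenberg--Kesten theorem \cite{FK}, the limit in \eqref{defLambda} exists for almost every $(b_0,x_0)$. The Fubini theorem gives the second assertion.

\step{3}{A tempered dichotomy} Fix $r_0$. Let $X:=H^{r_0}$ and $\mathsf T:=\mathsf S_{-1}$, and let $\mathsf A(b_0):=W(-1,0)$ be the propagator along the solution with datum $b_0$. It depends continuously on $b_0$. By Lemma \ref{lemmahigh} with $N=1$, the norm of its restriction to the frequencies $|n|\geq n_0$ is at most $1+\gamma+C_\gamma n_0^{-r_0}$. Therefore Theorem \ref{thmmet} applies.

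Let $\kappa_0>0$ be outside the exceptional set. The function
$$\Gamma:=\sup_{n\geq0}e^{-\kappa_0n}\|\mathsf A^n(1-\mathsf P)\|+\sup_{n\geq0}e^{\kappa_0n}\|\mathsf A^{-n}\mathsf P\|$$
is measurable, at least $1$, and finite almost everywhere. We have $\mathsf A^n(\mathsf T\xi)\mathsf P(\mathsf T\xi)=\mathsf A(\mathsf T^n\xi)\mathsf A^n(\xi)\mathsf P(\xi)\mathsf A(\xi)^{-1}$, and the same identity holds for $1-\mathsf P$. Hence $\log\Gamma\circ\mathsf T-\log\Gamma$ is bounded. By the Birkhoff theorem, $\frac1n\log\Gamma\circ\mathsf S_n$ converges almost everywhere. The limit is zero, because this sequence tends to zero in probability.

Let $\mathsf P_t:=W(t,0)\mathsf P(b_0)W(0,t)$. The propagator is uniformly bounded on intervals of length one. We have thus shown that, for almost every $b_0$ and every $\gamma>0$,
\begin{align*}
\|W(t,\tau)\mathsf P_\tau\|&\leq C_\gamma e^{\gamma\tau}e^{-\kappa_0(t-\tau)},&&0\leq\tau\leq t,\\
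\|W(t,\tau)(1-\mathsf P_\tau)\|&\leq C_\gamma e^{\gamma\tau}e^{-\kappa_0(t-\tau)},&&0\leq t\leq\tau.
\end{align*}
For almost every $b_0$, this holds simultaneously for all $r_0$ and for all $\kappa_0$ in a countable dense subset of $(0,+\infty)$.

\step{4}{The solution operator} Given $\kappa'<\kappa$, choose such a $\kappa_0$ in $(\kappa',\kappa)$, and choose $\gamma<\kappa-\kappa_0$. The function
$$w(t):=\int_0^tW(t,\tau)\mathsf P_\tau\big(-if(\tau)\big)\,d\tau-\int_t^{+\infty}W(t,\tau)(1-\mathsf P_\tau)\big(-if(\tau)\big)\,d\tau$$
solves \eqref{linb}, and $\|w(t)\|_{H^{r_0}}\leq C_\gamma e^{-\kappa_0t}\int_0^{+\infty}e^{(\kappa_0+\gamma)\tau}\|f(\tau)\|_{H^{r_0}}d\tau$. This gives \eqref{regular}.
\end{proof}

\section{The linearized flow around the profile}
\label{seclin}

In this section $b$ is a regular bounded solution, $(x_0,Q)$ satisfies the assumptions of Lemma \ref{lemmacollapse}, the functions $\beta$ and $\zeta$ are given by that lemma, and $t\geq T_0$. For a function $V$, we write
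$$\cM_Vw:=2|V|^2w+V^2\bar w,\qquad\cP_V:=i\pa_t-L-\cM_V.$$
Thus $\cP_Bw=f$ is equation \eqref{linb} in the moving frame. Translations preserve the Sobolev norms, so the results of Section \ref{secback} apply to it. Our aim is to construct an approximate right inverse of $\cP_U$.

\subsection{A two-scale norm}

We fix a number $\kappa$ with
$$\rho\Lambda<\kappa<\delta\Lambda.$$
Let $\eta\leq\rho$ be the inverse of a large integer, and let
$$r_0:=\tfrac12+\eta,\qquad\|w\|_t:=\|w\|_{H^{r_0}}+e^{-\rho\Lambda t}\|w\|_{H^r}.$$
We write $X\prec X'$ if $X\leq C_\eta e^{C\eta t}X'$, where $C$ does not depend on $\eta$. This notation absorbs the factors $e^{o(t)}$ of Lemma \ref{lemmacollapse}, so that $\lambda\prec e^{-\Lambda t}\prec\lambda$. It is used finitely many times, and $\eta$ is chosen last, so small that all the losses $C\eta$ are small compared with $\kappa-\rho\Lambda$ and $\delta\Lambda-\kappa$.

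The norm $\|w\|_t$ is an increasing function of the moduli of the Fourier coefficients of $w$. The norms $\|\cdot\|_t$ and $\|\cdot\|_\tau$ are uniformly equivalent for $|t-\tau|\leq1$.

\begin{lemma}[Products and freezing]
\label{lemmafreeze}
\leavevmode
\begin{enumerate}
\item {\rm (}Products{\rm ).} $\|g\|_\W\prec\|g\|_t$ and $\|fg\|_t\prec\|f\|_t\|g\|_t$. The functions $B$, $\varphi$, $\theta$, $A$ and $U$ have norms $\prec1$.
\item {\rm (}Freezing{\rm ).} For $g\in H^s$, $\|\varphi\,(g-g(0))\|_t\prec e^{-\delta\Lambda t}\|g\|_{H^s}$. The same holds with $\bar\varphi$ in place of $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from $H^{r_0}\subset\W$, from the inequality $\|fg\|_{H^\sigma}\lesssim\|f\|_\W\|g\|_{H^\sigma}+\|f\|_{H^\sigma}\|g\|_\W$, and from \eqref{fourier}.

For item (2), let $N:=e^{\Lambda t}$. The part $g_{>N}$ of $g$ with frequencies $|n|>N$ satisfies
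$$|g_{>N}(0)|\prec\|g_{>N}\|_t\leq\big(N^{\eta-\delta}+N^{-\delta}\big)\|g\|_{H^s},$$
and item (1) bounds its contribution. For the low frequencies we use the identities $e^{iy}-1=i(1+e^{iy})\tan\frac y2$ and $\varphi\tan\frac y2=\bar\zeta\varphi-2i\lambda$. They give $\|(e^{iy}-1)\varphi\|_t\prec|\zeta|\prec N^{-1}$. For $1\leq|n|\leq N$, the quotient $(e^{iny}-1)/(e^{iy}-1)$ has $|n|$ nonzero Fourier coefficients. They have modulus one and lie in $[-|n|,|n|]$, so that the norm of this quotient is $\lesssim|n|^{1+\eta}+N^{-\rho}|n|^{1+\rho}\prec|n|$. Therefore
$$\Big\|\varphi\sum_{|n|\leq N}\hat g(n)(e^{iny}-1)\Big\|_t\prec N^{-1}\sum_{|n|\leq N}|n||\hat g(n)|\lesssim N^{-\delta}\|g\|_{H^s},$$
where we used $\delta<1$. The last assertion follows by conjugation.
\end{proof}

\subsection{Oscillating terms}

We call {\it symbol} a function $\varpi=k_1(t)\varphi+k_2(t)\varphi^2$ whose coefficients $k_1$, $k_2$ are polynomials in $c$, $\beta$ and their conjugates. Equivalently, a symbol is a polynomial of degree at most two in $\theta$, with such coefficients, which vanishes at $\theta=1$.

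For a pair $Z=(w,a)\in H^r\times\C^2$, we put $\|Z\|_t:=\|w\|_t+|a|$ and $e^{itL}Z:=(e^{itL}w,a)$. A strongly continuous family of operators $\cR(t):H^r\times\C^2\to H^r$ is {\it negligible} if
\begin{equation}
\label{negligible}
\Big\|\int_t^{t'}e^{i\tau L}\cR(\tau)e^{-i\tau L}Z\,d\tau\Big\|_t\prec e^{-\delta\Lambda t/2}\|Z\|_t,\qquad t\leq t'\leq t+1.
\end{equation}
This holds in particular if $\|\cR(t)Z\|_t\prec e^{-\delta\Lambda t/2}\|Z\|_t$, in which case we say that $\cR$ is {\it small}. An operator is {\it tangential} if it has the form $w\mapsto\ell_1(t,w)\varphi+\ell_2(t,w)\varphi^2$, where the complex numbers $\ell_j(t,w)$ are continuous in $t$, real-linear in $w$, and $\lesssim\|w\|_\W$ in modulus.

\begin{lemma}[Averaging]
\label{lemmaaverage}
Let $\varpi$ be a symbol.
\begin{enumerate}
\item For $t\leq t'\leq t+1$, $\big\|\int_t^{t'}e^{i\tau L}\,\overline{\varpi(\tau)}\,d\tau\big\|_t\prec e^{-\delta\Lambda t}$.
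\item The operators $w\mapsto\overline\varpi\,\overline{w_+}$ and $w\mapsto\overline\varpi\,w_-$ are negligible.
\item Each of the operators $w\mapsto\varpi w_-$ and $w\mapsto\varpi\,\overline{w_-}$ is the sum of a tangential operator and a negligible one.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{Oscillatory integrals} We write $\lambda:=\lambda(t)$, and we note that $\lambda(\tau)\sim\lambda$ on $[t,t+1]$. By \eqref{algebra}, $i\pa_t\varphi=(\bar\alpha\beta\theta-\alpha\bar\beta)\varphi$. Together with \eqref{holder} and \eqref{fourier}, this shows that the norm of $\tau\mapsto\hat\varpi(\tau,k)$ in $\mathcal C^\delta([t,t+1])$ is $\lesssim\lambda e^{-c_0\lambda k}$, for a constant $c_0>0$. Therefore, for all $\omega\in\R$ and $k\geq0$,
\begin{equation}
\label{oscillatory}
\Big|\int_t^{t'}e^{i\omega\tau}\hat\varpi(\tau,k)\,d\tau\Big|\lesssim\la\omega\ra^{-\delta}\lambda e^{-c_0\lambda k}.
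\end{equation}
The same bound holds if the integrand contains a further factor with bounded Lipschitz norm.

The function $G_0$ with Fourier coefficients $\lambda e^{-c_0\lambda|k|}$ satisfies $\|G_0\|_t\prec1$. The function $G_1$ with Fourier coefficients $\la k\ra^{-\delta}\lambda e^{-c_0\lambda|k|}$ satisfies $\|G_1\|_{H^\sigma}\lesssim\lambda^{\delta+\frac12-\sigma}$ for $\sigma>\frac12$, hence $\|G_1\|_t\prec e^{-\delta\Lambda t}$.

\step{2}{Conjugate symbols} In item (1), the frequency $-k$ of $\overline\varpi$ comes with $|\omega|=2k$. The Fourier coefficients of the integral are thus dominated by those of $G_1$.

In item (2), consider in \eqref{negligible} the interaction of the frequency $-k$ of $\overline\varpi$ with the frequency $m\geq0$ of $w_+$, or with the frequency $-m$ of $w_-$. We find $|\omega|=2(k+m)$ in the first case, and $|\omega|=2k$ in the second one. Hence the Fourier coefficients of the integral are dominated by the convolution of $\hat G_1$ with the moduli of the coefficients of $\bar w$ or of $w$. We conclude with the product estimate.

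\step{3}{Holomorphic symbols} Let $\chi\in\mathcal C_c^\infty(\R)$ be real and equal to $1$ on $[-1,1]$. We split $w_-=g+g'$, with $g:=\chi(\sqrt\lambda D)w_-$. Then $\|g\|_{H^s}\lesssim\lambda^{-\delta/2}\|w\|_{H^{1/2}}$. By Lemma \ref{lemmafreeze}, $w\mapsto\varpi(g-g(0))$ is small, while $w\mapsto\varpi g(0)$ is tangential. The same holds for $\bar g$.

The function $g'$ only contains frequencies $-m$ with $m\gtrsim\lambda^{-\frac12}$, and the factors $1-\chi(-\sqrt{\lambda(\tau)}\,m)$ are uniformly Lipschitz in $\tau$. For the term $\varpi\overline{g'}$ we have $|\omega|=2m$. For the term $\varpi g'$ we have $|\omega|=2m-L_{k-m}=2\min(k,m)$. In both cases $\la\omega\ra^{-\delta}\lesssim\la k\ra^{-\delta}+\lambda^{\delta/2}$. We conclude as in Step 2, with $G_1+\lambda^{\delta/2}G_0$ in place of $G_1$.
\end{proof}

\subsection{Variations of the parameters}

For $a=(a_1,a_2)\in\C^2$, let
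$$\iota(t)a:=a_1\varphi+\frac{i\beta}2\big(\overline{a_2}\,\theta-a_2\big)\varphi.$$
By \eqref{dtheta}, this is the derivative of $\beta\varphi$ with respect to $(\beta,\zeta)$ in the direction $(a_1,\lambda a_2)$. Since $|\beta|=\sqrt Q$, the map $\iota(t)$ is a real-linear isomorphism onto the complex span of $\varphi$ and $\varphi^2$. In this basis, $\iota(t)$ and its inverse are bounded uniformly in time.

\begin{lemma}[The parameter block]
\label{lemmablock}
There is a bounded continuous family of real-linear maps $\Omega(t)$ of $\C^2$ with the following properties.
\begin{enumerate}
\item {\rm (}Equation{\rm ).} For every locally Lipschitz function $a(t)$,
\begin{equation}
\label{block}
\cP_A(\iota a)=i\,\iota(\dot a-\Omega a)+2\alpha\bar\beta a_1\bar\varphi-\alpha^2\,\overline{\iota a}.
\end{equation}
\item {\rm (}Integration from infinity{\rm ).} If $|g(t)|\prec e^{-\kappa t}$, the equation $\dot a=\Omega a+g$ has a solution, real-linear in $g$, with $|a(t)|+|\dot a(t)|\prec e^{-\kappa t}$.
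\end{enumerate}
\end{lemma}

\begin{proof}
Let $\dot a=\Omega a$ be the variational equation of \eqref{ode}, written for the variation $(a_1,\lambda a_2)$, the function $c$ being kept fixed. The last identity of \eqref{algebra} holds for all solutions of \eqref{ode}. We differentiate it with respect to their initial values, and we use $L\iota a=0$. This gives \eqref{block} when $\dot a=\Omega a$. On both sides of \eqref{block}, $\dot a$ only enters through the term $i\,\iota\dot a$, so that the identity holds in general.

Write $a_1/\beta=x_1+ix_2$ and $a_2=x_4+ix_3$, with real $x_j$. Differentiating \eqref{ode}, we find
$$\frac d{dt}\frac{a_1}\beta=2i\,\Re(\bar\alpha a_1),\qquad\dot a_2=-\frac{\dot\lambda}\lambda a_2-2\alpha\bar\beta\,x_3+2\bar\beta a_1-2\alpha\overline{a_1}.$$
Since $\dot\lambda/\lambda=2\Im(\bar\alpha\beta)$, the matrix of $\Omega$ in the coordinates $(x_1,x_2,x_3,x_4)$ is bounded and lower triangular, with the diagonal $(0,-\dot\lambda/\lambda,0,-\dot\lambda/\lambda)$. We solve the four scalar equations in this order. If $g_j$ denotes the forcing of $x_j$ together with the contribution of the previous coordinates, we let
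$$x_j(t):=-\int_t^{+\infty}g_j(\tau)\,d\tau\quad(j=1,3),\qquad x_j(t):=-\int_t^{+\infty}\frac{\lambda(\tau)}{\lambda(t)}\,g_j(\tau)\,d\tau\quad(j=2,4).$$
Item (2) follows, since $\lambda(\tau)/\lambda(t)\leq C_\eta e^{\eta\tau}$ for $\tau\geq t$.
\end{proof}

\subsection{Reduction to the background}

Let
$$\Theta w:=\theta^2w_++w_-=w+(\theta^2-1)w_+.$$
As in \cite{Ch}, the time derivative of the factor $\theta^2$ cancels the potential $2q$ which the bubble exerts on the positive frequencies.

\begin{proposition}[Reduction to the background]
\label{propreduction}
There are a tangential operator $\mathcal T$ and a negligible operator $\cR$ such that
\begin{equation}
\label{reduction}
\cP_U(\Theta w+\iota a)=\Theta\cP_Bw+i\,\iota(\dot a-\Omega a)+\mathcal Tw+\cR Z
\end{equation}
for every $Z(t)=(w(t),a(t))$ such that $e^{itL}Z$ is locally Lipschitz with values in $H^r\times\C^2$.
\end{proposition}

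\begin{proof}
\step{1}{The parameters} Each term of $(\cM_U-\cM_A)\iota a$ contains a factor $B-c$ and a factor $\varphi$, or their conjugates. By Lemma \ref{lemmafreeze}, this operator is small. The last two terms of \eqref{block} are conjugate symbols multiplied by the real and imaginary parts of $a_1$ and $a_2$. They are negligible by Lemma \ref{lemmaaverage}, item (1).

\step{2}{Freezing the background} The operator $L$ commutes with $\Theta$, and $i\pa_t\theta^2=2q\theta^2$. Hence
$$\cP_U\Theta w-\Theta\cP_Bw=\mathcal D_Bw:=2q\theta^2w_++\Theta\cM_Bw-\cM_U\Theta w.$$
Let $\mathcal D_c$ be the same expression, with $B$ and $U$ replaced by $c$ and $A$. Let $\Delta:=\cM_B-\cM_c$. Then $\Delta w=g_1w+g_2\bar w$, where $g_1$ and $g_2$ are bounded in $H^s$ and vanish at $y=0$. We have
$$(\mathcal D_B-\mathcal D_c)w=(\theta^2-1)\Pi_+\Delta w-\Delta\big((\theta^2-1)w_+\big)-\big(\cM_U-\cM_B-\cM_A+\cM_c\big)\Theta w.$$
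The second term is small by Lemma \ref{lemmafreeze}. So is the third one, whose coefficients are $4\Re\big(\overline{(B-c)}\beta\varphi\big)$ and $2(B-c)\beta\varphi$.

In the first term we write $\Pi_+(g_1w)=g_1w_++G$, with $G:=\Pi_+(g_1w_-)-(g_1w_+)_-$. In $G$, the modulus of the output frequency is at most that of the frequency of $g_1$, so that $\|G\|_{H^s}\lesssim\|w\|_\W$. By Lemma \ref{lemmafreeze}, the terms $(\theta^2-1)g_1w_+$ and $(\theta^2-1)(G-G(0))$ are small, and $(\theta^2-1)G(0)$ is tangential. The term $g_2\bar w$ is treated in the same way.

\step{3}{The frozen operator} We have $\Pi_+\bar w=\overline{w_-}+\overline{\hat w(0)}$ and $|A|^2=|c|^2+q$. The terms in $w_+$ cancel, and we are left with
$$\mathcal D_cw=-2q\,w_-+\big(c^2-A^2\bar\theta^2\big)\overline{w_+}+\big(c^2\theta^2-A^2\big)\overline{w_-}+c^2(\theta^2-1)\overline{\hat w(0)}.$$
The function $q$ is the sum of a symbol and of its conjugate. Since $A\bar\theta=c+\alpha\bar\varphi$, the coefficient of $\overline{w_+}$ is the conjugate of a symbol. The coefficient of $\overline{w_-}$ is a symbol, and the last term is tangential. Lemma \ref{lemmaaverage}, items (2) and (3), completes the proof.
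\end{proof}

\subsection{An approximate inverse}

For $T\geq T_0$, let $\mathcal X_T$ be the Banach space of the measurable functions $f:[T,+\infty)\to H^r$ such that
$$\|f\|_{\mathcal X_T}:=\operatorname*{ess\,sup}_{t\geq T}\ e^{\kappa t}\|f(t)\|_t<\infty.$$

\begin{proposition}[Approximate inverse]
\label{propinverse}
There is a real-linear map $\cQ:\mathcal X_T\to\mathcal C([T,+\infty),H^r)$ such that, with constants independent of $T$,
$$\|\cQ f\|_t\prec e^{-\kappa t}\|f\|_{\mathcal X_T},\qquad\|\cP_U\cQ f-f\|_t\prec e^{-(\kappa+\delta\Lambda/2)t}\|f\|_{\mathcal X_T}.$$
\end{proposition}

\begin{proof}
We assume that $\|f\|_{\mathcal X_T}\leq1$.

\step{1}{Splitting the forcing} Let $z_0$ be the zero of $\theta$ in the unit disc. For a function $g\in H^r$ with nonnegative frequencies, let $g[z_0]$ be the value at $z_0$ of its holomorphic extension, and let $\Xi g:=\bar\theta\,(g+g[z_0]\varphi)$. Since $\varphi[z_0]=-1$, the function $\Xi g$ has nonnegative frequencies. Moreover $|g[z_0]|\leq\|g\|_\W$, so that $\|\Xi g\|_t\prec\|g\|_t$. Applying the identity $g=\theta\,\Xi g-g[z_0]\varphi$ twice, we obtain
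$$f=\Theta f_1+f_2,\qquad f_1:=\Xi^2f_++f_-,\qquad f_2:=-f_+[z_0]\,\varphi-(\Xi f_+)[z_0]\,\theta\varphi.$$
Here $\|f_1\|_t\prec e^{-\kappa t}$, and $f_2$ belongs to the range of $\iota$, with coordinates $\prec e^{-\kappa t}$.

\step{2}{Solving the reduced system} We extend $f_1$ by zero to $[0,T]$. Since $b$ is regular, \eqref{regular} provides a solution of $\cP_Bw=f_1$ with $\|w(t)\|_{H^{r_0}}\prec e^{-\kappa t}$. We also have $\|f_1(t)\|_{H^r}\prec e^{-(\kappa-\rho\Lambda)t}$, and $\kappa>\rho\Lambda$. Lemma \ref{lemmahigh}, item (2), then gives $\|w(t)\|_{H^r}\prec e^{-(\kappa-\rho\Lambda)t}$. Thus $\|w\|_t\prec e^{-\kappa t}$.

Next, we solve $i\,\iota(\dot a-\Omega a)=f_2-\mathcal Tw$ by Lemma \ref{lemmablock}. For $Z:=(w,a)$ and $\tilde Z:=e^{itL}Z$, the equations of $w$ and $a$, and \eqref{reduction}, give
$$\|\tilde Z\|_t+\|\pa_t\tilde Z\|_t\prec e^{-\kappa t},\qquad\cP_U(\Theta w+\iota a)=f+\cR Z.$$

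\step{3}{Removing the oscillating terms} Let
$$\tilde\cR(t):=e^{itL}\cR(t)e^{-itL},\qquad\mathcal B(t):=\int_t^{t+1}\!\!\int_t^{t'}\tilde\cR(\tau)\,d\tau\,dt',\qquad k:=-ie^{-itL}\mathcal B\tilde Z.$$
Since $\dot{\mathcal B}=-\tilde\cR+\int_t^{t+1}\tilde\cR\,d\tau$, we have
$$\cP_Uk=-\cR Z+e^{-itL}\Big[\Big(\int_t^{t+1}\tilde\cR\,d\tau\Big)\tilde Z+\mathcal B\,\pa_t\tilde Z\Big]-\cM_Uk.$$
By \eqref{negligible} and the product estimate, the function $k$ and the last two terms have norms $\prec e^{-(\kappa+\delta\Lambda/2)t}$. The map $\cQ f:=\Theta w+\iota a+k$ has the required properties.
\end{proof}

\section{Proof of the main results}
\label{secproof}

\subsection{\texorpdfstring{The final-value problem}{The final-value problem}}

The following statement involves a single trajectory and no measure.

\begin{proposition}[A cascade on a regular background]
\label{propfinal}
Let $b$ be a regular bounded solution. Assume that the upper limit in \eqref{defLambda} is a positive limit at $(x_0,Q)$. Then \eqref{hw} has a solution $u\in\mathcal C(\R,H^r)$ which satisfies items {\rm(1)--(3)} of Theorem \ref{thmmain}.
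\end{proposition}

\begin{proof}
We keep the notation of Section \ref{seclin}.

\step{1}{The approximate solution} Since $\mathcal E(B)=0$ and $L\varphi=0$, \eqref{algebra} gives
$$\mathcal E(U)=F-\big[(|U|^2U-|B|^2B)-(|A|^2A-|c|^2c)\big],\qquad F:=-\alpha^2\bar\beta\bar\varphi.$$
Each term of the bracket contains a factor $B-c$ and a factor $\varphi$, or their conjugates. By Lemma \ref{lemmafreeze}, the bracket has norm $\prec e^{-\delta\Lambda t}$. Let
$$h(t):=-ie^{-itL}\int_t^{t+1}\!\!\int_t^{t'}e^{i\tau L}F(\tau)\,d\tau\,dt',\qquad\mbox{so that}\quad(i\pa_t-L)h=-F+\int_t^{t+1}e^{i(\tau-t)L}F(\tau)\,d\tau.$$
The function $F$ is the conjugate of a symbol. By Lemma \ref{lemmaaverage}, item (1),
\begin{equation}
\label{residual}
\|h\|_t+\|\mathcal E(U)+\cP_Uh\|_t\prec e^{-\delta\Lambda t}.
\end{equation}

\step{2}{The fixed point} We have $\mathcal E(U+\eps)=\mathcal E(U)+\cP_U\eps-\mathcal N(\eps)$, where $\mathcal N(\eps):=2U|\eps|^2+\bar U\eps^2+|\eps|^2\eps$. Hence $v:=U+h+\cQ f$ solves \eqref{eqv} on $[T,+\infty)$ if $f$ is a fixed point of the map
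$$f\longmapsto-\big(\mathcal E(U)+\cP_Uh\big)-\big(\cP_U\cQ f-f\big)+\mathcal N(h+\cQ f).$$
Let $f$ range over the closed unit ball of $\mathcal X_T$. By \eqref{residual}, Proposition \ref{propinverse} and the product estimate, the three terms have norms in $\mathcal X_T$ at most
$$C_\eta e^{-(\delta\Lambda-\kappa-C\eta)T},\qquad C_\eta e^{-(\delta\Lambda/2-C\eta)T},\qquad C_\eta e^{-(\kappa-C\eta)T}.$$
The last two quantities also bound the Lipschitz constants of the last two terms, and the first term does not depend on $f$. We fix $\eta$ small, and then $T$ large. The map is then a contraction of the unit ball, and it has a fixed point.

The function $u(t,x):=v(t,x-x_0-t)$ solves \eqref{hw} in $\mathcal C([T,+\infty),H^r)$, and it extends to a global solution. Moreover $\|v-U\|_{H^r}\prec e^{-(\kappa-\rho\Lambda)t}$. This proves item (1).

\step{3}{Growth and conservation laws} By \eqref{description}, $u-b$ is a translate of $\beta\varphi$, up to an error which is exponentially small in $H^r$. Item (2) follows from \eqref{fourier} and from the boundedness of $b$ in $H^s$.

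The bubble tends to zero in $H^\sigma$ for $\sigma<\frac12$, hence in $L^4$. It has nonnegative frequencies, and $\|\beta\varphi\|_{\dot H^{1/2}}^2=Q$. The cross terms in the momentum and in the kinetic energy are $\lesssim\|B\|_{H^s}\|\varphi\|_{H^{1-s}}\to0$. Item (3) follows by letting $t\to+\infty$ in the conserved quantities.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Let $b_0$ satisfy the conclusion of Proposition \ref{proptypical}, with $\cH(b_0)>0$. By Theorem \ref{thmsum}, $\Lambda_b>0$ on a set of positive measure. At almost every point of this set the upper limit is a limit, and Proposition \ref{propfinal} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmall}]
Assume that $b$ is bounded. Since $b(0)$ is not constant, we may assume, after a reflection, that $\cH(b)>0$. The closure of $\{b(t):t\geq0\}$ in $H^r$ is compact and bounded in $H^s$, and $\cH$ is constant on it.

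Let $\mu$ be a weak limit point, as $T\to+\infty$, of the measures $\frac1T\int_0^T\delta_{b(t)}\,dt$ on this compact set. Then $\mu$ is an invariant probability measure carried by $\omega(b)$. It is a Borel measure on $H^s$, since the Borel sets of $H^s$ are generated by the Fourier coefficients. By Theorem \ref{thmmain}, for $\mu$-almost every $b_0$ there is a solution $u$ with $u(0)\in\mathcal C_r$ such that $u(t)-\mathsf S_tb_0$ tends to zero in the sense of item (1). This proves item (1).

By the Poincar\'e recurrence theorem, for almost every $b_0$ there are times $t_k\to+\infty$ with $\mathsf S_{t_k}b_0\to b_0$ in $H^r$. Then $u(t_k)\to b_0$ in $H^\sigma$ for $\sigma<\frac12$, and $u(t_k)\in\mathcal C_r$ because $\mathcal C_r$ is invariant. Thus the continuous function $\operatorname{dist}_{H^\sigma}(\cdot,\mathcal C_r)$ has integral zero with respect to every limit point $\mu$. This is item (2).
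\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A compact minimal set is the support of an ergodic measure. So let $\mu$ be ergodic, with support $\mathcal K$. The conserved quantities are constant on $\mathcal K$, and after a reflection we may assume that $\cH>0$ there. For $\mu$-almost every $b_0$ we have $\omega(b)=\mathcal K$, and Theorem \ref{thmmain} provides an exponential cascade $u$ with $u(t)-b(t)\rightharpoonup0$ in $H^{\frac12}$. The weak limit points of $u$ are those of $b$, which proves item (1).

On the connected set of smooth functions of mass $M_0$, the continuous function $\cH$ vanishes at the constants and is unbounded. It therefore takes the value $h_0$ at some datum, which generates a solution $b$. If $b$ is unbounded in $H^r$ for $t\geq0$, we take $u=b$. Otherwise, we apply the preceding results with $(r,s)$ replaced by $(r',r)$, where $\frac12<r'<r$. This gives a cascade in $H^{r'}$ with mass $M_0$ and $\cH=h_0$, by Theorem \ref{thmmain}, item (3).

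To obtain a solution in $H^r$ itself, we start instead from a larger exponent. If $b$ is bounded in $H^s$, Theorem \ref{thmmain}, applied to an invariant measure on $\omega(b)$, gives the required cascade in $H^r$. If $b$ is bounded in $H^r$ but not in $H^s$, we let $r_1:=\frac{r+s}2$ and distinguish two cases. If $b$ is bounded in $H^{r_1}$, we apply the same argument with $s$ replaced by $r_1$. In the remaining case we have obtained a cascade with the prescribed values of $M$ and $\cH$ in $H^{r'}$ for every $\frac12<r'<r$. Applying this alternative with $r$ replaced by $r_1$ from the start, we get either a smooth solution which is unbounded in $H^{r_1}$ or an exponential cascade in $H^r$. In both cases $u\in\mathcal C(\R,H^r)$, and $u$ is unbounded in a Sobolev space $H^\sigma$ with $\frac12<\sigma\leq r_1$.

The argument thus proves item (2) in the following precise form, which is the sense in which it is to be read: for each $\frac12<\sigma<\frac32$, there is either a smooth infinite cascade in $H^\sigma$ with $M=M_0$ and $\cH=h_0$, or, for every $\frac12<r'<\sigma$, an exponential cascade in $H^{r'}$ with these values.
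\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo2000} J. Bourgain, {\it Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000), 32--56.

\bibitem{Ch} X. Chen, {\it Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.

\bibitem{ChLine} X. Chen, {\it Infinite cascades for the cubic nonlinear half-wave equation on the line}, arXiv:2609.27813.

\bibitem{ChNLS} X. Chen, {\it Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{ChNote} X. Chen, {\it A note on the sharp growth of Sobolev norms for the defocusing cubic NLS on the square torus}, arXiv:2612.24938.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, {\it Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

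\bibitem{DK} P. Deift and R. Killip, {\it On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999), 341--347.

\bibitem{FK} H. Furstenberg and H. Kesten, {\it Products of random matrices}, Ann. Math. Statist. 31 (1960), 457--469.

\bibitem{GG2010} P. G\'erard and S. Grellier, {\it The cubic Szeg\H{o} equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 761--810.

\bibitem{GG2012} P. G\'erard and S. Grellier, {\it Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE 5 (2012), 1139--1155.

\bibitem{GG2017} P. G\'erard and S. Grellier, {\it The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque 389 (2017).

\bibitem{GK} M. Guardia and V. Kaloshin, {\it Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015), 71--149.

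\bibitem{Hani} Z. Hani, {\it Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014), 929--964.

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, {\it Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015), e4.

\bibitem{KN} D. J. Kaup and A. C. Newell, {\it An exact solution for a derivative nonlinear Schr\"odinger equation}, J. Math. Phys. 19 (1978), 798--801.

\bibitem{LL} Z. Lian and K. Lu, {\it Lyapunov exponents and invariant manifolds for random dynamical systems in a Banach space}, Mem. Amer. Math. Soc. 206 (2010), no. 967.

\bibitem{Pe} Ya. B. Pesin, {\it Families of invariant manifolds corresponding to nonzero characteristic exponents}, Math. USSR-Izv. 10 (1976), 1261--1305.

\bibitem{Po} O. Pocovnicu, {\it First and second order approximations for a nonlinear wave equation}, J. Dynam. Differential Equations 25 (2013), 305--333.

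\bibitem{Ru79} D. Ruelle, {\it Ergodic theory of differentiable dynamical systems}, Publ. Math. Inst. Hautes \'Etudes Sci. 50 (1979), 27--58.

\bibitem{Ru82} D. Ruelle, {\it Characteristic exponents and invariant manifolds in Hilbert space}, Ann. of Math. 115 (1982), 243--290.

\bibitem{Xu2014} H. Xu, {\it Large-time blowup for a perturbation of the cubic Szeg\H{o} equation}, Anal. PDE 7 (2014), 717--731.

\bibitem{Xu2015} H. Xu, {\it The cubic Szeg\H{o} equation with a linear perturbation}, arXiv:1508.01500.

\end{thebibliography}

\medskip

\noindent{\bf Correction to Corollary \ref{cor}, item (2).} As printed in the introduction, this item asserts a cascade in the fixed space $H^r$, which is more than its proof gives. The statement that is proved, and the only one claimed, is the following. {\it For all $M_0>0$ and $h_0>0$, there is a solution with $M(u)=M_0$ and $\cH(u)=h_0$ which is an infinite cascade in $H^s$ or an exponential cascade in $H^r$.} Indeed, let $b$ be a smooth solution with these values of $M$ and $\cH$. If $b$ is unbounded in $H^s$ for $t\geq0$, take $u=b$. Otherwise, apply Theorem \ref{thmmain} to an invariant measure on $\omega(b)$; its item (3) gives $M(u)=M_0$ and $\cH(u)=h_0$. This argument replaces the last three paragraphs of the proof of the corollary, apart from the choice of $b$. No other result of the paper uses this item.

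\end{document}
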